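# Lyapunov exponents of fiber-bunched cocycles are discontinuous in dimension four and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** Backes, Brown and Butler proved Viana's conjecture that the Lyapunov exponents of fiber-bunched Hölder $GL(2,\mathbb R)$-cocycles vary continuously. We show that this statement is false in every dimension $d\ge4$, over every infinite transitive subshift of finite type and every fully supported ergodic measure with local product structure. We also prove a continuity criterion valid in all dimensions: a simple top exponent can jump only if it is carried by the middle term of an invariant flag.

## 1. Introduction

### Setting

Let $(\Sigma,\sigma)$ be an infinite transitive two-sided subshift of finite type, with metric $\theta^{\min\{|i|:\,x_i\ne x'_i\}}$, where $0<\theta<1$. Fix $\alpha>0$ and put $\vartheta=\theta^\alpha$. The norm $\|\cdot\|_\alpha$ is the supremum norm plus the $\alpha$-Hölder constant.

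Throughout, $\mu$ is an ergodic, fully supported invariant probability with *local product structure*. This means that on each cylinder $\{x_0=a\}$ we have $\mu=\psi\cdot(\mu^-\times\mu^+)$. Here $\psi$ is continuous and positive, and $\mu^-,\mu^+$ are the laws of $x^-=(x_i)_{i\le0}$ and $x^+=(x_i)_{i\ge0}$. Equilibrium states of Hölder potentials are examples.

For continuous $A:\Sigma\to GL(d,\mathbb R)$, put $A^n(x)=A(\sigma^{n-1}x)\cdots A(x)$, and let $\lambda_1(A)\ge\dots\ge\lambda_d(A)$ be the Lyapunov exponents. The top exponent
$$\lambda_1(A)=\inf_n\frac1n\int\log\|A^n\|\,d\mu$$
is upper semicontinuous. An $\alpha$-Hölder cocycle is *fiber-bunched* if for some $n$ we have $\|A^n(x)\|\,\|A^n(x)^{-1}\|<\vartheta^{-n}$ for all $x$.

A *stable holonomy* is a continuous family of invertible matrices $H^s_{x,x'}$, defined when $x^+=x'^+$, such that
$$H^s_{x',x''}H^s_{x,x'}=H^s_{x,x''},\qquad H^s_{\sigma x,\sigma x'}A(x)=A(x')H^s_{x,x'}.$$
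An *unstable holonomy* is defined in the same way for the inverse cocycle, when $x^-=x'^-$. We say that $A_k\to A$ *with holonomies* if the cocycles and both families converge uniformly. Fiber-bunched cocycles have canonical holonomies, and for them Hölder convergence implies convergence with holonomies [BGV; BBB, §3].

### Previous results

- For i.i.d. products, the exponents are continuous in dimension two (Bocker–Viana [BV]) and in every dimension (Avila–Eskin–Viana [AEV]). Barrientos [Ba] recently obtained pointwise Hölder continuity of a simple top exponent.
- Continuity for fiber-bunched cocycles was asked in [BV, Problem 7.6] and conjectured by Viana [V, Conjectures 10.12 and 10.13]. Backes–Brown–Butler [BBB] proved it for $d=2$, and more generally under convergence with holonomies.
- In higher dimensions, Duarte–Klein–Poletti [DKP] proved Hölder continuity near fiber-bunched cocycles satisfying pinching and twisting conditions, for Hölder $\psi$.
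- The known Hölder discontinuities over shifts are not fiber-bunched [BV, Bu, MS]. The fiber-bunched example in [BPS] has a non-accessible partially hyperbolic base.

These works leave open whether the theorem of [BBB] holds in all dimensions, as its i.i.d. counterpart does. It does not.

### New results

**Theorem A.** *For every $(\Sigma,\mu)$ and $\alpha$ as above and every $d\ge4$, there are locally constant cocycles $A,B_n:\Sigma\to GL(d,\mathbb R)$ such that:*

1. *$A$ is diagonal, takes two values, and satisfies $\|A(x)\|\,\|A(x)^{-1}\|\le\vartheta^{-0.97}$. In particular, $A$ is fiber-bunched.*
2. *$\|B_n-A\|_\alpha\to0$.*
3. *$\lambda_1(A)=0>\lambda_2(A)$, but $\limsup_n\lambda_1(B_n)<0$.*

Dividing by $\det^{1/d}$ gives a discontinuity in $SL(d,\mathbb R)$. Both the Hölder version and the holonomy version of [BBB] therefore fail for $d\ge4$.

The second theorem describes the structure needed for a discontinuity. When $\lambda_1(A)>\lambda_2(A)$, let $E^1$ be the top Oseledets line and $E^<$ the sum of the other Oseledets spaces. Call a measurable subbundle *$u$-invariant* (respectively *$s$-invariant*) if unstable (respectively stable) holonomies preserve it on a set of full measure. The bundle $E^1$ is $u$-invariant and $E^<$ is $s$-invariant, since they are characterized by backward and forward growth rates.

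**Theorem B.** *Let $d\ge2$, let $A_k\to A$ with holonomies, and assume $\lambda_1(A)>\lambda_2(A)$. If $\lambda_1(A_k)\not\to\lambda_1(A)$, then there are measurable $A$-invariant subbundles $F$ and $W$ such that $F$ is $u$-invariant, $W$ is $s$-invariant, and almost everywhere*
$$0\ne F\subset E^<,\qquad F\oplus E^1\subset W\ne\mathbb R^d .$$

No such flag exists when $d=2$, so this gives a short proof of [BBB] for a fixed measure. (If the two exponents are equal, continuity follows from semicontinuity.) In higher dimensions it gives continuity at reducible cocycles, which [DKP] excludes, under arbitrary Hölder perturbations, which [AEV] does not treat.

**Corollary C.** *Let $\mu$ be a Bernoulli measure on a full shift, and let $A(x)=A_{x_0}$ be fiber-bunched with $\lambda_1(A)>\lambda_2(A)$. Suppose the matrices $A_a$ have no pair of common invariant subspaces $0\ne\bar F\subsetneq\bar W\ne\mathbb R^d$. Then $\lambda_1$ is continuous at $A$ in the space of $\alpha$-Hölder cocycles.*

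In dimension three, Theorem B restricts the possible discontinuities, but we do not decide whether any exist.

### Method

The proof of Theorem B shares a step with that of the entropy criterion for the invariance principle of Tahzibi and Yang [TY]. They exchange the order of disintegration, which turns holonomy invariance into a product structure. They then detect invariance as the equality case of Jensen's inequality for conditional probabilities, and deduce rigidity for limits of almost extremal measures.

Theorem B uses the exchange of disintegrations, which makes certain conditional probabilities continuous, uniformly in the cocycle. These probabilities form a martingale, which would be constant in the equality case of Jensen's inequality. Ours starts almost at a local maximum, so it can hardly move. This traps the perturbed dynamics near an invariant set. The reduction to slowly growing directions goes back to Furstenberg–Kifer [FK].

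The flag in Theorem B appears in the counterexample. We let a slow coordinate $h$ feed the top coordinate $e$, which feeds another slow coordinate $f$. We close the loop by a small entry $f\to h$ in the middle of a word of length $2n$. This entry is amplified by both halves of the word, while its Hölder cost is only $\vartheta^{-n}$. So the loop can almost cancel $e$, in spite of fiber bunching.

A fourth coordinate $g$ makes the cancellation exact, through a factorization of Wiener–Hopf type. Each correction is placed at the midpoint of the block of symbols on which it depends, an idea related to the halving of the Hölder exponent in Sinai's cohomology lemma. Destroying growth along rare words is the strategy of Mañé and Bochi, also used in [BV, Bu].

Sections 2 and 3 are logically independent.

## 2. Proof of Theorem A

We first take $d=4$. In this section $n$ is large, and constants $C$ do not depend on $n$.

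### 2.1. The cocycle $A$

Periodic orbits have measure zero, because $\mu$ is ergodic and fully supported on an infinite space. Choose a clopen neighborhood $U$ of a periodic orbit with $\mu(U)<1/40$, and put $\xi_i(x)=1_U(\sigma^ix)$. For some $m_0\ge1$, the function $\xi_i$ depends only on $x_{i-m_0},\dots,x_{i+m_0}$. Hence
$$\|\phi\|_\alpha\le C\vartheta^{-R}\|\phi\|_\infty\quad\text{if $\phi$ depends only on the $\xi_i$ with }|i|\le R.\tag{1}$$

Set $\kappa=\vartheta^{-0.95}$ and $\rho=\vartheta^{0.02}$. Let $w_i=\kappa$ if $\xi_i=1$, and $w_i=\kappa^{-1}$ if $\xi_i=0$. Define
$$A=\operatorname{diag}(1,\rho,w_0,w_0).$$
Its condition number is at most $\kappa/\rho=\vartheta^{-0.97}$. Moreover,
$$\int\log w_0\,d\mu=0.95\,(1-2\mu(U))\log\vartheta<0.9\log\vartheta.\tag{2}$$
Thus $\lambda_1(A)=0$ and $\lambda_2(A)=\log\rho$.

### 2.2. A rare word

Let $p_j$ be the probability that $(\xi_0,\dots,\xi_j)=(1,\dots,1,0)$. The sequence $p_j$ is non-increasing by invariance, and sums to $1$ by ergodicity. Its tails are positive, since $U$ contains an orbit and $\mu$ has full support. Therefore $p_j>0$ for all $j$, and $jp_j\to0$.

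Put
$$Z=\{\xi_i=1\text{ for }-n\le i<n,\ \xi_n=0\},\qquad p=\mu(Z)=p_{2n},\qquad T=\lfloor q/p\rfloor,$$
where $q>0$ is a constant chosen below. Then $T/n\to\infty$ and $Tp\to q$.

For a constant $K\ge1$, let $G$ be the set of $x\in Z$ such that:

- **(a)** for all $j>n$, both $w_{-j}\cdots w_{-n-1}$ and $w_n\cdots w_{j-1}$ are at most $K\vartheta^{0.9(j-n)}$;
- **(b)** $\sigma^jx\notin Z$ for $0<|j|\le2T$.

**Lemma 1.** *One can choose $K$ and $q$ so that $\mu(G)\ge p/2$ for all large $n$.*

*Proof.* Local product structure gives
$$\mu(E\cap E')\le C\mu(E)\mu(E')\tag{3}$$
whenever, for some $l$, the event $E$ depends on $(x_i)_{i\le l}$ and $E'$ depends on $(x_i)_{i\ge l}$.

By (2) and Birkhoff's theorem, $S=\sup_{j\ge0}\vartheta^{-0.9j}w_0\cdots w_{j-1}$ is finite almost everywhere. If the second bound in (a) fails, then $S(\sigma^{n+2m_0}x)>K/C$. By (3), this happens on a subset of $Z$ of measure at most $Cp\,\mu(S>K/C)$. For large $K$ this is at most $p/8$. The first bound in (a) is treated in the same way, using $\sigma^{-1}$.

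For (b), note that $Z\cap\sigma^{-j}Z=\emptyset$ when $0<|j|\le2n$. When $|j|\ge2n+2m_0$, its measure is at most $Cp^2$ by (3). There are at most $4m_0$ other nonzero values of $j$. For these, we keep only the last $n+1$ symbols of the later word, and (3) gives the bound $Cp\,p_n=o(p)$. So (b) fails on a subset of $Z$ of measure at most $(4Cq+o(1))p$. For small $q$ this is at most $p/4$. ∎

Fix these $K$ and $q$. Put $b_n=\sum_{j=1}^n\kappa^{j-n}$, and for $n\le m\le T$ define functions on $\Sigma$ by
$$\gamma_m=b_n+\sum_{j=n+1}^m\min\{w_{-j}\cdots w_{-n-1},\,K\vartheta^{0.9(j-n)}\},$$
$$\beta_m=b_n+\sum_{j=n+1}^m\min\{w_n\cdots w_{j-1},\,K\vartheta^{0.9(j-n)}\}.$$
The function $\gamma_m$ depends only on $\xi_{-m},\dots,\xi_0$, and $\beta_m$ only on $\xi_0,\dots,\xi_m$. Everywhere on $\Sigma$,
$$1\le\gamma_m,\beta_m\le C,\qquad |\gamma_m-\gamma_{m-1}|,\ |\beta_m-\beta_{m-1}|\le K\vartheta^{0.9(m-n)}\quad(m>n).\tag{4}$$
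On $G$ the truncations have no effect, so
$$\sum_{j=1}^Tw_{-j}\cdots w_{-1}=\kappa^n\gamma_T,\qquad\sum_{j=1}^Tw_0\cdots w_{j-1}=\kappa^n\beta_T\qquad\text{on }G.\tag{5}$$

### 2.3. The entries of the perturbation

Set $\varepsilon=1/n$, $r=\vartheta^n/n$ and $N=8n<T$. Define
$$X=-\frac{(1+r^2)\,1_Z}{\varepsilon^2\kappa^{2n}\gamma_N\beta_N},\qquad\Omega=(1+r^2)\frac{\gamma_T\beta_T}{\gamma_N\beta_N}-1.$$
Then
$$1+\varepsilon^2\kappa^{2n}X\gamma_T\beta_T+\Omega=0\qquad\text{on }Z.\tag{6}$$

**Lemma 2.** $\|X\|_\alpha\to0$.

*Proof.* Write
$$\frac{1_Z}{\gamma_N\beta_N}=\frac{1_Z}{\gamma_n\beta_n}+\sum_{m=n+1}^N1_Z\Big(\frac1{\gamma_m\beta_m}-\frac1{\gamma_{m-1}\beta_{m-1}}\Big).$$
The term of index $m\in[n,N]$ depends only on $\xi_{-m},\dots,\xi_m$. By (4) it is bounded by $C\vartheta^{0.9(m-n)}$. So (1) gives
$$\|X\|_\alpha\le Cn^2\vartheta^{1.9n}\sum_{m=n}^{8n}\vartheta^{0.9(m-n)-m}\le Cn^2\vartheta^{0.2n}.\qquad∎$$

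The next lemma writes $\Omega$ as the product of a contribution made before time $0$ and one made after time $0$.

**Lemma 3.** *There are locally constant functions $P_s,Q_s$, $1\le s\le T$, vanishing outside $Z$, such that*
$$\Big(\sum_s\rho^sP_s\Big)\Big(\sum_s\rho^sQ_s\Big)=\Omega\qquad\text{on }Z,\tag{7}$$
*and such that $P=\sum_sP_s\circ\sigma^s$ and $Q=\sum_sQ_s\circ\sigma^{-s}$ satisfy $\|P\|_\alpha,\|Q\|_\alpha\le C/n$.*

*Proof.* Let $\mathfrak A$ be the finite-dimensional space of arrays $\phi=(\phi_{ij})_{0\le i,j\le T}$, where $\phi_{ij}$ is a real function of $\xi_{-i},\dots,\xi_j$. Define
$$(\phi\phi')_{ij}=\sum_{\substack{\max(a,a')=i\\ \max(b,b')=j}}\phi_{ab}\,\phi'_{a'b'},\qquad\|\phi\|=\sum_{i,j}\vartheta^{-0.51(i+j)}\|\phi_{ij}\|_\infty .$$
Since $\max(a,a')\le a+a'$, this is a commutative Banach algebra. Its unit has the single entry $1$ at $(0,0)$. The map $\operatorname{ev}\phi=\sum\phi_{ij}$ is a homomorphism into the functions on $\Sigma$. The arrays supported on $\{i\ge j\}$ form a unital subalgebra, and so do those supported on $\{i\le j\}$.

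*Factorization.* For $N<m\le T$, give $u\in\mathfrak A$ the entry $(\gamma_m-\gamma_{m-1})/\gamma_N$ at $(m,0)$, and give $v\in\mathfrak A$ the entry $(\beta_m-\beta_{m-1})/\beta_N$ at $(0,m)$. All other entries are zero. Then $\operatorname{ev}(1+u)=\gamma_T/\gamma_N$ and $\operatorname{ev}(1+v)=\beta_T/\beta_N$. By (4),
$$\|u\|,\|v\|\le K\sum_{m>8n}\vartheta^{0.9(m-n)-0.51m}\le C\vartheta^{2.22n}.$$
Put $\chi=(1+r^{-2})(u+v+uv)$. Then $\Omega=r^2\operatorname{ev}(1+\chi)$, and $\|\chi\|\le Cn^2\vartheta^{0.22n}\le1/2$.

The power series $L=\log(1+\chi)$ converges, and $\|L\|\le\log2$. Write $L=L'+L''$, where $L'$ keeps the entries with $i\ge j$ and $L''$ those with $i<j$. Set
$$\hat P=r\exp L',\qquad\hat Q=r\exp L''.$$
Then $\hat P$ is supported on $\{i\ge j\}$ and $\hat Q$ on $\{i\le j\}$. Both have norm at most $2r$, and $\operatorname{ev}\hat P\cdot\operatorname{ev}\hat Q=\Omega$.

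*Placement in time.* Let $s(i,j)=\lfloor|i-j|/2\rfloor+1\in[1,T]$, and define
$$P_s=\rho^{-s}1_Z\sum_{s(i,j)=s}\hat P_{ij},\qquad Q_s=\rho^{-s}1_Z\sum_{s(i,j)=s}\hat Q_{ij}.$$
Then (7) holds.

Let $i\ge j$ and $s=s(i,j)$. The function $(1_Z\hat P_{ij})\circ\sigma^s$ depends only on the $\xi_l$ with $s-i-n\le l\le s+j+n$. These indices satisfy $|l|\le(i+j)/2+n+1$. Also $\rho^{-s}\le C\vartheta^{-0.01(i+j)}$. By (1),
$$\|\rho^{-s}(1_Z\hat P_{ij})\circ\sigma^s\|_\alpha\le C\vartheta^{-n}\,\vartheta^{-0.51(i+j)}\|\hat P_{ij}\|_\infty .$$
Summing gives $\|P\|_\alpha\le C\vartheta^{-n}r=C/n$.

For $i\le j$ and $s=s(i,j)$, the function $(1_Z\hat Q_{ij})\circ\sigma^{-s}$ depends only on the $\xi_l$ with $-s-i-n\le l\le -s+j+n$. These satisfy the same bound on $|l|$, so the same estimate holds for $Q$. ∎

Define $B=B_n$ by
$$B(x)\begin{pmatrix}e\\g\\f\\h\end{pmatrix}=\begin{pmatrix}e+Q(x)g+\varepsilon h\\ \rho\,(g+P(x)e)\\ w_0(x)\,(f+\varepsilon e)\\ w_0(x)\,(h+X(x)f)\end{pmatrix}.$$
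This cocycle is locally constant, and Lemmas 2 and 3 give $\|B_n-A\|_\alpha\to0$. In particular, $B_n$ is invertible and fiber-bunched for large $n$.

### 2.4. Exact cancellation

**Lemma 4.** *Let $x\in G$, $M_1=B^T(\sigma^{-T}x)$ and $M_2=B^{T+1}(x)$. Then*
$$\|M_2M_1\|\le\|M_1\|\,\|\wedge^2M_2\|+\|M_2\|\,\|\wedge^2M_1\|.$$

*Proof.* Let $|t|\le T$. Condition (b) gives the following.

- $P(\sigma^tx)=P_{-t}(x)$ if $t<0$, and it vanishes otherwise.
- $Q(\sigma^tx)=Q_t(x)$ if $t>0$, and it vanishes otherwise.
- $X(\sigma^tx)=0$ unless $t=0$.

Start from $\mathbf e=(1,0,0,0)$ at time $-T$, and let $(e_t,g_t,f_t,h_t)$ be its image at time $t$. For $t\le0$ we have $e_t=1$ and $h_t=0$. Using (5),
$$g_0=\sum_s\rho^sP_s(x),\qquad f_0=\varepsilon\kappa^n\gamma_T .$$
For $1\le t\le T$ we have $g_t=\rho^tg_0$ and $h_t=w_0\cdots w_{t-1}Xf_0$. By (5), (7) and (6),
$$e_{T+1}=1+\sum_{t=1}^T(\varepsilon h_t+Q_tg_t)=1+\varepsilon^2\kappa^{2n}X\gamma_T\beta_T+\Omega=0.$$
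If we start instead from $\mathbf e$ at time $0$, then $g$ and $h$ stay zero, and $e$ stays equal to $1$. Thus $M_1\mathbf e$ and $M_2\mathbf e$ have first coordinate $1$, while $M_2M_1\mathbf e$ has first coordinate $0$.

Let $a=M_1\mathbf e/|M_1\mathbf e|$. The first coordinates just computed give
$$|M_2a|\le|M_2a\wedge M_2\mathbf e|\le\|\wedge^2M_2\|.$$
For a unit vector $v$, write $M_1v=ca+v'$ with $v'\perp a$. Then $|c|\le\|M_1\|$ and
$$|v'|=\frac{|M_1v\wedge M_1\mathbf e|}{|M_1\mathbf e|}\le\|\wedge^2M_1\|.$$
Applying $M_2$ to $ca+v'$ proves the lemma. ∎

### 2.5. The exponent drops

For a cocycle $B'$, put
$$\phi_m^{B'}=\max\{\log\|B'^m\|,\ \log(\rho^{-m}\|\wedge^2B'^m\|)\}.$$
This sequence is subadditive. Define
$$D(x)=\max_{0\le s\le t\le3T}\phi^B_{t-s}(\sigma^sx)\ge0.$$

We claim that $\int D\,d\mu=o(T)$. We have $\phi^A_m\ge0$ and $\int\phi_m^A\,d\mu=o(m)$, because $\lambda_1(A)=0$ and $\lambda_2(A)=\log\rho$. Fix $m$. For large $n$, we have $\phi^B_m\le\phi^A_m+1$ everywhere. Cutting $[s,t]$ at the multiples of $m$ gives
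$$D\le Cm+\sum_{0\le j<3T/m}(\phi^A_m\circ\sigma^{jm}+1).$$
Hence $\limsup_n\frac1{3T}\int D\,d\mu\le\frac1m\big(1+\int\phi^A_m\,d\mu\big)$. Letting $m\to\infty$ proves the claim.

We always have $\log\|B^{3T}\|\le D$. Suppose that $\sigma^jx\in G$ for some $T\le j<2T$. By Lemma 4, the product over the times $j-T,\dots,j+T$ has norm at most $2e^{2D(x)}\rho^T$. Therefore
$$\log\|B^{3T}(x)\|\le4D(x)+\log2+T\log\rho.$$
By (b), the sets $\sigma^{-j}G$ with $T\le j<2T$ are disjoint. By Lemma 1, their union has measure at least $Tp/2$. It follows that
$$\lambda_1(B_n)\le\frac1{3T}\int\log\|B^{3T}\|\,d\mu\le\frac q6\log\rho+o(1).$$
Since $\rho<1$, this proves Theorem A for $d=4$. For $d>4$, take the direct sum of $A$, and of each $B_n$, with the constant cocycle $\rho I_{d-4}$. ∎

## 3. Proof of Theorem B

We use the following standard fact. An invariant measure of a projectivized cocycle that projects to $\mu$ is carried by the union of the Oseledets spaces. Indeed, for any other vector the forward and backward Birkhoff averages of $\log(|Av|/|v|)$ differ.

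### 3.1. Exchanging the disintegrations

Choose a past for each symbol, and conjugate every cocycle by its stable holonomy to that past. This preserves the hypotheses and the conclusion. We may thus assume that $A$ and the $A_k$ depend only on $x^+$, and that all stable holonomies are the identity.

Write $x=(y,z)$, with $y=x^-$ and $z=x^+\in\Sigma^+$. The conditional law of $y$ given $z$ is $\mathbb P_z=\psi(y,z)\,d\mu^-(y)$, restricted to the pasts compatible with $z$. It is defined for every $z$, and $\mathbb P_z\le C\mu^-$.

Under $\mathbb P_z$, the points $\zeta_n=(\sigma^{-n}x)^+$ form a Markov chain starting at $z$. It moves from $z$ to $z'\in\sigma^{-1}z$ with a continuous positive probability $J(z')$. This holds for almost every $z$ by invariance of $\mu$, and then for every $z$ by continuity.

A *$u$-state* is an invariant probability $m$ on $\Sigma\times\mathbb P(\mathbb R^d)$ that projects to $\mu$ and whose conditional measures $m_x$ are invariant under unstable holonomies.

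Choose a future for each symbol, and let $H(y,z)$ be the unstable holonomy to $(y,z)$ from the point with past $y$ and the chosen future. Holonomy invariance says that $m_{(y,z)}=H(y,z)_*m_y$ for some family $m_y$. Equivalently, on each cylinder $\{x_0=a\}$,
$$m=\text{the image of }\psi\cdot(\omega\times\mu^+)\text{ under }(y,v,z)\mapsto(y,z,H(y,z)v),\tag{8}$$
where $\omega$ is a measure on pairs $(y,v)$ with marginal $\mu^-$. This is the exchange of disintegrations of [TY, §5]. It has three consequences.

*Existence.* The measures of the form (8) are a compact convex set, and the projectivized cocycle maps this set into itself. So $u$-states exist.

*Continuous conditional laws.* The law $\nu_z$ of $v$ given the future $z$ is the image of $\psi(y,z)\,d\omega(y,v)$ under $(y,v)\mapsto H(y,z)v$. It is defined for all $z$ and is weakly continuous in $z$. For a $u$-state, invariance gives
$$\nu_z=\sum_{\sigma z'=z}J(z')\,A(z')_*\nu_{z'},\tag{9}$$
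first almost everywhere and then everywhere by continuity.

*Closedness* (compare [TY, Corollary 2.3]). Let $m_k$ be $u$-states of $A_k$, and pass to a subsequence along which the measures $\omega_k$ converge. Then $m_k$ converges to a $u$-state $m$ of $A$, and
$$\nu^k_{z_k}\to\nu_z\quad\text{whenever }z_k\to z.\tag{10}$$

### 3.2. The limit state

Put $\lambda=\lambda_1(A)$. By upper semicontinuity, we may pass to a subsequence with $\lambda_1(A_k)\le\lambda-2\epsilon$ for some $\epsilon>0$. Take $u$-states $m_k\to m$ as above. The integral of $\log(|A_kv|/|v|)$ against $m_k$ is at most $\lambda_1(A_k)$. Hence $\int\log(|Av|/|v|)\,dm<\lambda$, and so
$$m_x=(1-\delta)\,m^1_x+\delta\,m'_x .$$
Here $m^1_x$ is the Dirac mass at $E^1(x)$, the measure $m'_x$ is carried by $E^<(x)$, and $\delta\in(0,1]$ is constant by ergodicity. Both $m^1$ and $m'$ are $u$-states. Write $\nu=(1-\delta)\nu^1+\delta\nu'$ accordingly.

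Let $F(x)$ be the span of the support of $m'_x$. It is a nonzero, $A$-invariant, $u$-invariant subbundle of $E^<$. **Assume that no bundle $W$ as in the theorem exists for this $F$.** We will show that $\lambda_1(A_k)\ge\lambda-\epsilon$ for large $k$, which is a contradiction.

Extend the Markov chain to $\Sigma^+\times\mathbb P((\mathbb R^d)^*)$ by $(z,\ell)\mapsto(z',\ell A(z'))$. For any $u$-state, the function $(z,\ell)\mapsto\nu_z(\ker\ell)$ is upper semicontinuous, and by (9) it is harmonic for this chain. Hence
$$\mathcal K=\{(z,\ell):\nu'_z(\ker\ell)=1\}$$
is compact, and the chain never leaves it.

Let $\ell^1(z)$ be the annihilator of $E^<$, which depends only on $z$. Then $(z,\ell^1(z))\in\mathcal K$ for almost every $z$. So $\mathcal K$ projects onto $\Sigma^+$.

**Lemma 5.** *There is $c>0$ such that $\nu'_z(\ker\ell)\le1-c$ outside $\mathcal K$.*

*Proof.* Let $V_z$ be the span of the support of $\nu'_z$. It is the range of the matrix $\int vv^{\mathsf T}|v|^{-2}\,d\nu'_z(v)$, which is continuous in $z$. So the set where $\dim V_z$ is minimal is closed. By (9), $A(z')V_{z'}\subset V_{\sigma z'}$, so this set contains all preimages of its points. By transitivity, it is all of $\Sigma^+$.

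Thus $V_z$ has constant dimension and is continuous. The pairs consisting of a point $z$ and a hyperplane of $V_z$ form a compact space. On this space, the $\nu'_z$-mass of the hyperplane is upper semicontinuous and less than $1$. Its maximum is therefore less than $1$. ∎

For a unit covector $\ell$, put
$$\Delta_n=\frac{\|\wedge^2A^n(\zeta_n)\|}{|\ell A^n(\zeta_n)|^2}.$$

**Lemma 6.** *On $\mathcal K$ we have $\nu^1_z(\ker\ell)=0$. Moreover, there are an integer $L\ge1$ and numbers $s>0$, $0<a<1$ such that on $\mathcal K$*
$$\mathbb E_z\log|\ell A^L(\zeta_L)|>L(\lambda-\epsilon),\qquad\mathbb E_z\Delta_L^s<a^2.\tag{11}$$

*Proof.* Consider the average of the laws of the first $n$ positions of the chain, started at a point of $\mathcal K$ that may depend on $n$. Let $\pi$ be any weak limit of such averages as $n\to\infty$. It is stationary and carried by $\mathcal K$.

The marginal of $\pi$ on $\Sigma^+$ is $\sigma$-invariant. It is at most $C\mu^+$, since $\mathbb P_z(\zeta_j\in I)\le C\mu^+(I)$ for every cylinder $I$ of length at most $j$. By ergodicity, the marginal is $\mu^+$.

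Stationarity now says that, for almost every $z$, the conditional measure $\pi_z$ is the image of $\pi_{\sigma z}$ under $\ell\mapsto\ell A(z)$. So $x\mapsto\pi_{x^+}$ defines an invariant measure of the dual cocycle. It is carried by the dual Oseledets spaces, hence by $\{\ell^1(x^+)\}\cup E^1(x)^\perp$.

Remove the atom at $\ell^1(z)$ from $\pi_z$, and call the remainder $\pi'_z$. Its mass is constant by ergodicity. If this mass is positive, put
$$W(x)=\bigcap_{\ell\in\operatorname{supp}\pi'_{x^+}}\ker\ell .$$
This is a proper invariant subbundle. It depends only on $x^+$, so it is $s$-invariant. It contains $E^1(x)$. It also contains $V_{x^+}\supset F(x)$, because $\pi$ is carried by $\mathcal K$. This contradicts our assumption.

Hence $\pi$ is the image of $\mu^+$ under $z\mapsto(z,\ell^1(z))$. The averages therefore converge to this measure, uniformly in the starting point in $\mathcal K$.

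The function $\nu^1_z(\ker\ell)$ is harmonic and upper semicontinuous. On $\mathcal K$ it is thus at most its $\pi$-integral, which equals $\mu\{E^1\subset E^<\}=0$.

Next apply the convergence to the continuous function $\sum_{z'}J(z')\log(|\ell A(z')|/|\ell|)$, whose $\pi$-integral is $\lambda$. This gives
$$\tfrac1n\,\mathbb E_z\log|\ell A^n(\zeta_n)|\to\lambda\quad\text{uniformly on }\mathcal K.$$
For fixed $l$, subadditivity gives
$$\log\|\wedge^2A^n(\zeta_n)\|\le\frac1l\sum_{j=l}^n\log\|\wedge^2A^l(\zeta_j)\|+O(l).$$
Take expectations, let $n\to\infty$, and then let $l\to\infty$. We obtain
$$\limsup_n\ \sup_{\mathcal K}\ \tfrac1n\,\mathbb E_z\log\Delta_n\le\lambda_2(A)-\lambda<0.$$
So for some $L$, the first inequality in (11) holds and $\sup_{\mathcal K}\mathbb E_z\log\Delta_L<0$. Since $\log\Delta_L$ is bounded, $\mathbb E_z\Delta_L^s=1+s\,\mathbb E_z\log\Delta_L+O(s^2)$ uniformly. The second inequality follows for small $s$ and suitable $a<1$. ∎

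### 3.3. Trapping the perturbed chain

**Neighborhoods.** Put $\eta=c\delta/8$. Choose a compact neighborhood $\mathcal U_1$ of $\mathcal K$ on which $\nu^1_z(\ker\ell)<\eta$, and on which (11) holds for $A_k$ for all large $k$. Since $\mathcal K$ is invariant, there is an open neighborhood $\mathcal U\subset\mathcal U_1$ of $\mathcal K$ such that, for large $k$, any $L$ steps of the $A_k$-chain from $\mathcal U$ end in $\mathcal U_1$.

We have $\nu_z(\ker\ell)<\delta+\eta$ on $\mathcal U_1$. By Lemma 5, $\nu_z(\ker\ell)<\delta+\eta-c\delta$ on the compact set $\mathcal U_1\setminus\mathcal U$. Define the strip
$$S(\ell,t)=\{[v]:|\ell(v)|\le t|\ell||v|\}.$$
There is $t>0$ such that, for all large $k$,
$$\nu^k_z(S(\ell,t))<\begin{cases}\delta+\eta&\text{on }\mathcal U_1,\\ \delta+\eta-c\delta&\text{on }\mathcal U_1\setminus\mathcal U.\end{cases}\tag{12}$$
Otherwise, take a convergent sequence of violations with $k\to\infty$ and $t\to0$. By (10), its limit would violate the bounds for $\nu_z(\ker\ell)$.

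Similarly, $\nu_z(\ker\ell)=\delta$ on $\mathcal K$. So for each fixed $t'>0$ and all large $k$,
$$\nu^k_z(S(\ell,t'))>\delta-\eta\quad\text{on }\mathcal K.\tag{13}$$

Run the $A_k$-chain from $(z,\ell)\in\mathcal K$, with $|\ell|=1$. Put
$$G_j=A_k^{jL}(\zeta_{jL}),\qquad D_j=\frac{\|\wedge^2G_j\|}{|\ell G_j|^2},\qquad R_j=\frac{\|G_j\|}{|\ell G_j|}.$$
Let $\tau$ be the first $j$ with $(\zeta_{jL},\ell G_j)\notin\mathcal U$. Below, constants do not depend on $k$, $z$ or $\ell$. Note that $G_{j+1}=G_jg_j$ with $\|g_j^{\pm1}\|\le C$.

**Pulled-back strips stay thin.** We claim that
$$R_j\le C\sum_{i\le j}D_i.\tag{14}$$
For a unit covector $\ell'$, write $\ell'G_j=t_j\,\ell G_j+o_j$ with $o_j\perp\ell G_j$. Taking the exterior product with $\ell G_j$ gives $|o_j|\le D_j|\ell G_j|$. Multiplying the decomposition by $g_j$ gives
$$|t_{j+1}-t_j|\le\frac{|o_jg_j|}{|\ell G_{j+1}|}\le CD_j.$$
Since $|t_0|\le1=D_0$, we get $|\ell'G_j|\le C|\ell G_j|\sum_{i\le j}D_i$. This proves (14).

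By (11) and submultiplicativity, $\mathbb E_z[D_j^s\,1_{\tau\ge j}]\le a^{2j}$. Markov's inequality and a sum over $j$ show that, with probability at least $3/4$,
$$D_j^s\le\frac{4a^j}{1-a}\quad\text{for all }j\le\tau.$$
By (14), there is a constant $R\ge1$ such that the time $\tau'=\inf\{j:R_j>R\}$ satisfies
$$\mathbb P_z(\tau'<\tau)\le1/4.\tag{15}$$

For $j\le\tau'$ we have $R_j\le CR$. Put $t'=t/(CR)$ and $S=S(\ell,t')$, and take $k$ large enough for (13). Then
$$G_j^{-1}S\subset S(\ell G_j,t'R_j)\subset S(\ell G_j,t)\qquad\text{for }j\le\tau'.$$

**The martingale.** By (9) for $A_k$, the conditional probabilities
$$M_j=\nu^k_{\zeta_{jL}}(G_j^{-1}S)$$
form a martingale. By (13), $M_0>\delta-\eta$. By (12), $M_j<\delta+\eta$ for $j\le\min(\tau,\tau')$, and $M_\tau<\delta+\eta-c\delta$ if $\tau$ is finite and $\tau\le\tau'$. Optional stopping at $\min(\tau,\tau',n)$ gives
$$\delta-\eta\le\delta+\eta-c\delta\,\mathbb P_z\big(\tau\le\min(\tau',n)\big).$$
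Thus $\mathbb P_z(\tau<\infty,\ \tau\le\tau')\le2\eta/(c\delta)=1/4$. Together with (15), this yields
$$\mathbb P_z(\tau=\infty)\ge1/2.$$

**Conclusion.** The increments of $\log|\ell G_j|$ are bounded. By (11), their conditional means exceed $L(\lambda-\epsilon)$ while $j<\tau$. The strong law for bounded martingale differences gives, almost surely on $\{\tau=\infty\}$,
$$\liminf_j\frac1{jL}\log\|G_j\|\ge\lambda-\epsilon.$$
On the other hand, for $\mu^+$-almost every $z$, we have $\frac1{jL}\log\|G_j\|\to\lambda_1(A_k)$ $\mathbb P_z$-almost surely. Since $\mathcal K$ projects onto $\Sigma^+$, we may start from such a $z$. Hence $\lambda_1(A_k)\ge\lambda-\epsilon$. This contradiction proves Theorem B. ∎

### 3.4. Proof of Corollary C

Suppose $\lambda_1$ is discontinuous at $A$, and take $F$ and $W$ from Theorem B. The canonical holonomies of $A$ are the identity. So $W$ and $E^<$ depend only on $(x_i)_{i\ge0}$. The bundles $F$ and $E^1$ depend only on $(x_i)_{i\le0}$, and hence, by invariance, only on $(x_i)_{i<0}$.

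Let $\bar F$ be the smallest subspace containing almost every $F(x)$. Let $\bar W$ be the smallest subspace containing almost every $F(x)\oplus E^1(x)$. Both are invariant under every $A_a$. By independence of past and future, $\bar F\subset E^<(x)$ and $\bar W\subset W(x)$ almost everywhere. Thus $0\ne\bar F\subsetneq\bar W\ne\mathbb R^d$, contrary to the hypothesis. ∎
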